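# Global exact controllability of the one-dimensional compressible Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two global controllability theorems for the one-dimensional barotropic compressible Navier–Stokes equations, with no smallness assumption on the data or the target.

1. A force supported in any open set can prescribe the flow map exactly, on any compact interior interval and in any positive time.
2. Boundary controls can drive every initial state exactly to every constant state, in a time independent of the initial state. This includes the state of rest, where the linearized system is not null controllable.

We also deduce local exact controllability to rest in dimensions two and three.

## 1. Introduction

We consider
$$
\rho_t+(\rho u)_x=0,\qquad \rho(u_t+uu_x)+p(\rho)_x=u_{xx}+f. \tag{1.1}
$$
Throughout, $p\in C([0,\infty))\cap C^2((0,\infty))$ satisfies $p(0)=0$, $p'>0$ and
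$$
p\le C(1+H),\qquad\text{where}\quad H(\rho)=\rho\int_1^\rho\frac{p(s)-p(1)}{s^2}\,ds. \tag{1.2}
$$
The function $H$ is convex, nonnegative and continuous on $[0,\infty)$. Every law $p=c\rho^\gamma$ with $c,\gamma>0$ is allowed.

A *state* on a compact interval is a pair $(\rho,u)\in H^1\times H^1$ with $\rho>0$. In one dimension, *solution* always means strong solution:
$$
\rho>0,\qquad \rho\in C_tH^1_x\cap C^1_tL^2_x,\qquad u\in L^2_tH^2_x\cap H^1_tL^2_x. \tag{1.3}
$$
The flow map $\varphi$ is defined by $\varphi_t=u(t,\varphi)$ and $\varphi(0,x)=x$.

### Previous results

*Lagrangian controllability.* Following Horsin's work on the Burgers equation [14], Koike, Sueur and Vergara-Hermosilla [17] showed that a localized force can move finitely many particles exactly to prescribed positions. In their theorem the gas starts in a constant state of rest, and the targets are close to the initial positions. They leave open the case of other initial data. They also note that all known controllability results for compressible Navier–Stokes flows are local, and they ask for global ones. For incompressible fluids, global approximate Lagrangian controllability is due to Glass and Horsin [10, 11] and to Liao, Sueur and Zhang [19].

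*Eulerian controllability.* Ervedoza, Glass, Guerrero and Puel [8] proved local exact boundary controllability to constant states $(\bar\rho,\bar u)$ with $\bar u\ne0$. This was extended to trajectories whose flow flushes the interval [9], to higher dimensions [7], to heat-conducting gases [22] and to magnetohydrodynamics [24]. All these results are local and exclude the state of rest. At rest, the linearized system is not null controllable [4, 23]. Amosova's local result [1], in Lagrangian coordinates, assumes that the initial density is that of the target.

### New results

**Theorem 1 (small-time global exact control of the flow map).** *Let $L,T>0$ and let $\omega\subset(0,L)$ be open and nonempty. Let $(\rho_0,u_0)$ be any state on $[0,L]$ with $u_0(0)=u_0(L)=0$. Let $I\subset(0,L)$ be a compact interval, and let $\psi\in H^2(I)$ satisfy $\psi'>0$ and $\psi(I)\subset(0,L)$.*

*Then there is $f\in L^2((0,T)\times(0,L))$, supported in $[0,T]\times\omega$, such that (1.1) with these data and $u(t,0)=u(t,L)=0$ has a solution on $[0,T]$ satisfying*
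$$
\varphi(T,x)=\psi(x)\qquad\text{for all }x\in I.
$$

In particular, any interior interval can be moved exactly onto any other. Likewise, any finite ordered family of interior particles can be moved onto any other family of the same size. This answers both questions of [17] in the setting of that paper. The theorem is false for $I=[0,L]$; see Remark 4.2.

In the next two theorems $f=0$. As in [7, 8], the controls are the boundary values of the velocity and the inflow values of the density. They are read off from the solution.

**Theorem 2 (global exact controllability in uniform time).** *Assume also that $p$ is real-analytic on $(0,\infty)$. For all $L>0$, $\bar\rho>0$ and $\bar u\in\mathbb R$, there is $T_0$ with the following property. For every state $(\rho_0,u_0)$ on $[0,L]$ and every $T\ge T_0$, system (1.1) with $f=0$ has a solution on $[0,T]\times[0,L]$ such that*
$$
(\rho,u)(0)=(\rho_0,u_0),\qquad(\rho,u)(T)=(\bar\rho,\bar u).
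$$

**Theorem 3 (control to rest in dimensions two and three).** *Let $\Omega\subset\mathbb R^d$, $d\in\{2,3\}$, be a smooth bounded domain. Let $p=c\rho^\gamma$ with $c>0$ and $\gamma\ge1$. Let $\mu>0$, $d\lambda+2\mu\ge0$ and $\bar\rho>0$. There are $\delta,T>0$ such that, whenever $\|(\rho_0-\bar\rho,u_0)\|_{H^3(\Omega)}\le\delta$, the system*
$$
\rho_t+\operatorname{div}(\rho u)=0,\qquad \rho(u_t+u\cdot\nabla u)+\nabla p(\rho)=\mu\Delta u+(\lambda+\mu)\nabla\operatorname{div}u
$$
*has a solution in $(0,T)\times\Omega$ going from $(\rho_0,u_0)$ to $(\bar\rho,0)$, with $\rho\in C_tW^{1,6}$ and $u\in C_tH^2\cap L^2_tW^{2,6}$.*

To our knowledge, Theorems 1 and 2 are the first global controllability theorems for the nonlinear compressible Navier–Stokes equations. The case $\bar u=0$ of Theorem 2 is new even for small data.

We do not decide whether $T_0$ can be taken arbitrarily small. For the viscous Burgers equation it cannot [12]. We also do not treat large data in higher dimensions.

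### Method

The proofs rest on three constructions.

* **Evacuation (§3).** A strong outflow empties an interval in an arbitrarily short time. The speed of sound is no obstacle.
* **Shooting (§4).** Once almost all the gas is in $\omega$, we arrange it as a miniature copy of the target and launch it ballistically. A fixed point on the initial density removes the error exactly.
* **Stopping (§5).** A nonlinear Runge-type theorem approximates small solutions that decay exponentially by solutions that are exactly at rest after a finite time. This gives a flow that flushes the interval and then stops, as Coron's return method [5] requires.

We use several classical tools: Kazhikhov's momentum potential [3], Kanel's effective velocity [15], relative energy [6], and Angenent's parameter trick [2]. Solving a parabolic equation sideways in Gevrey classes is a known control technique [13, 18, 20]. Runge approximation of harmonic functions plays a related role for incompressible fluids [10].

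## 2. Preliminaries

For a solution on $[0,a]$ with $u(t,0)=0$, put $m(t,x)=\int_0^x\rho$, and let $X(t,\cdot)$ be the inverse of $m(t,\cdot)$. Thus $X(t,y)$ is the position of the particle with mass label $y$, and
$$
X_y=1/\rho,\qquad X_t=u,\qquad\varphi(t,X(0,y))=X(t,y).
$$

### The outflow problem

Consider (1.1) on $[0,a]$ with
$$
f=0,\qquad u(t,0)=0,\qquad u(t,a)=U(t)\ge0, \tag{2.1}
$$
where $U\in W^{2,\infty}$ and the initial state satisfies these boundary conditions.

Local existence follows from the standard iteration between the transport equation and the linear parabolic equation for $u$ (cf. [3]). No boundary value is needed for $\rho$, since nothing flows in. The existence time depends only on $U$ and on bounds for $\|(\rho_0,u_0)\|_{H^1}$ and $1/\rho_0$.

The usual $L^2$ estimate for the difference of two solutions gives uniqueness, also in the presence of a force. By interpolation it gives continuous dependence in the uniform norm, for families of solutions bounded in (1.3) with density bounded below.

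The momentum equation lets us define a potential $w$ by
$$
w_x=\rho u,\qquad w_t=u_x-p-\rho u^2,\qquad w(0,0)=0.
$$
With $D=\partial_t+u\partial_x$, we have $Dw=u_x-p$ and $D\log\rho=-u_x$. Hence
$$
D(w+\log\rho)=-p. \tag{2.2}
$$
Differentiating in the mass label shows that $B=u+\rho_x/\rho^2$ satisfies
$$
DB=-\rho p'(\rho)(B-u). \tag{2.3}
$$
Finally, $g=u-Ux/a$ vanishes at both ends and satisfies
$$
\frac12\frac d{dt}\int\rho g^2+\int g_x^2=\int pg_x-\frac Ua\int\rho g^2-\Big(U'+\frac{U^2}a\Big)\int\rho g\,\frac xa. \tag{2.4}
$$

**Lemma 2.1.** *A solution of (1.1), (2.1) can be continued as long as $\rho$ stays bounded. If $U=0$, it is global. In that case, on bounded time intervals, its norms in (1.3) and $1/\rho$ are bounded in terms of $\|(\rho_0,u_0)\|_{H^1}$ and $\max 1/\rho_0$.*

*Proof.* Suppose $\rho$ is bounded on a bounded time interval. By (2.4), $\int\rho u^2$ and $\|u\|_{L^2H^1}$ are bounded. Hence so are $\|w_x\|_{L^1}$ and
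$$
\frac d{dt}\int w=U-\int(p+\rho u^2).
$$
Thus $w$ is bounded, and (2.2) bounds $\rho$ from below. Integrating (2.3) along trajectories bounds $\|\rho_x\|_{L^2}$. Now multiply
$$
g_t-g_{xx}/\rho=-ug_x-p_x/\rho-(U'x+Uu)/a
$$
by $-g_{xx}$. Since $\|u\|_\infty^2$ is integrable in time, Gronwall's lemma bounds $u$ in $L^\infty H^1\cap L^2H^2$. So the solution continues.

If $U=0$, the energy $\int(\rho u^2/2+H(\rho))$ decreases. By (1.2), this bounds $\int(p+\rho u^2)$, hence $w$. Then (2.2) bounds $\rho$ from above. ∎

### Changing the state inside the control region

Shrinking $\omega$, we assume from now on that it is an interval. A *controlled solution* is a solution on $[0,L]$ with $u=0$ at both ends, whose force lies in $L^2$ and vanishes for $x$ outside a compact subset of $\omega$.

**Lemma 2.2.** *Let $(\rho,u)$ be a controlled solution on $[t_0,t_1]$. Let $(\rho_*,u_*)$ be a state that has the same mass as $(\rho,u)(t_1)$ and equals it outside a compact subset of $\omega$. Then there is a controlled solution on $[t_0,t_1]$ with the same initial state and with final state $(\rho_*,u_*)$.*

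*Proof.* Let $M$ be the total mass. Solutions with zero boundary velocity and an arbitrary $L^2$ force correspond exactly to maps
$$
X\in H^1_tH^2_y\cap H^2_tL^2_y,\qquad X_y>0,\quad X(t,0)=0,\quad X(t,M)=L.
$$
The force is given by $f/\rho=X_{tt}-\big(X_{ty}/X_y-p(1/X_y)\big)_y$.

In these variables the two final states differ by an element of $H^2\times H^1$. It is supported in the interior of a compact interval $Y$ with $X(t_1,Y)\subset\omega$. By the trace theorem and a cutoff, there is $Z\in H^1_tH^2_y\cap H^2_tL^2_y$, supported in $y\in Y$, such that $(Z,Z_t)(t_1)$ is this difference.

Take a smooth $\theta:[0,\infty)\to[0,1]$ equal to $1$ near $0$ and to $0$ on $[1,\infty)$. Set
$$
\tilde X=X+\theta\big((t_1-t)/\tau\big)Z.
$$
For small $\tau$ and $t\in[t_1-\tau,t_1]$, the function $\tilde X_y$ is uniformly close to a convex combination of the two final specific volumes. It is therefore positive. The endpoints of $Y$ keep their trajectories, which lie in $\omega$ during this time. So the solution is changed only within a compact subset of $\omega$. ∎

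## 3. Evacuation

Call a state on an interval *$\delta$-empty* if $u$ vanishes at both endpoints and
$$
\int\Big(\rho+\rho u^2+\big(H(\rho)-H(0)\big)_+\Big)\,dx\le\delta.
$$

**Proposition 3.1.** *For each $K>0$ there is $\tau_0>0$ with the following property. Let $(\rho_0,u_0)$ be a state on $[0,a]$ such that*
$$
u_0(0)=u_0(a)=0,\qquad(\max\rho_0)\exp\int\rho_0|u_0|\le K.
$$
*For all $\tau\in(0,\tau_0]$ and $\delta>0$, there is $U\ge0$ such that the solution of (1.1), (2.1) exists on $[0,2\tau]$ and is $\delta$-empty at time $2\tau$.*

*Proof.* Put $P=p(2K)$ and choose $\tau_0$ with $e^{2P\tau_0}<2$. Take
$$
U(t)=\Lambda\,t^2(\tau-t)_+^2,\qquad\Lambda\ge1.
$$
The constants below may depend on $\tau$ and the data, but not on $\Lambda$.

*Step 1: the density stays bounded.* The function $\Theta=e^{-w}$ satisfies
$$
\Theta_t=(\Theta_x/\rho)_x+p\,\Theta,\qquad\Theta_x/\rho=-u\Theta.
$$
The flux $\Theta_x/\rho$ vanishes at $x=0$ and is nonpositive at $x=a$. As long as $\rho\le2K$, testing with $(e^{-Pt}\Theta-\max\Theta(0))_+$ gives
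$$
\Theta\le e^{Pt}\max\Theta(0).
$$
By (2.2), $\rho/\Theta$ decreases along trajectories. The oscillation of $w(0,\cdot)$ is at most $\int\rho_0|u_0|$. Therefore $\rho\le e^{Pt}K<2K$ for $t\le2\tau$.

By continuity and Lemma 2.1, the solution exists on $[0,2\tau]$. Using (2.2) again,
$$
\rho\le2K,\qquad|w+\log\rho|\le C. \tag{3.1}
$$

*Step 2: the remaining mass $m_*=m(\tau,a)$ is at most $C/\Lambda$.* The total outflow satisfies $\int_0^\tau\rho(t,a)U\,dt\le Ka$. By Jensen's inequality,
$$
\int_0^\tau\log\rho(t,a)\,dt\le\tau\log\frac{Ka}\tau-\int_0^\tau\log U\,dt\le C-\tau\log\Lambda.
$$
Let $W(t,x)=\int_0^tw(s,x)\,ds$. By (3.1), $W(\tau,a)\ge\tau\log\Lambda-C$. Moreover, $W_x=m(0,x)-m(t,x)$ is bounded in absolute value by $Ka$.

A particle with label $y<m_*$ stays in $[0,a]$ up to time $\tau$. Along its trajectory,
$$
\frac d{dt}W(t,X)=w(t,X)+\big(m(0,X)-y\big)X_t.
$$
The last term is an exact time derivative, so
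$$
\int_0^\tau w(t,X)\,dt=W(\tau,X(\tau,y))-\int_{X(0,y)}^{X(\tau,y)}\big(m(0,x)-y\big)\,dx\ge W(\tau,a)-2Ka^2.
$$
By (3.1), it follows that
$$
\int_0^\tau\log X_y(t,y)\,dt\ge\tau\log\Lambda-C\qquad(0<y<m_*).
$$
On the other hand, $\int_0^{m_*}X_y\,dy\le a$. By Jensen's inequality, the average of the left side over $y\in(0,m_*)$ is at most $\tau\log(a/m_*)$. Hence $m_*\le C/\Lambda$.

*Step 3: the kinetic energy disappears.* From (2.4) and (3.1),
$$
\frac d{dt}\int\rho g^2+\int g_x^2\le C(1+|U'|+U^2)^2.
$$
So $\int\rho u^2\le C\Lambda^4$ at time $\tau$. On $[\tau,2\tau]$ we have $U=0$ and $\int\rho u^2\le am_*\int u_x^2$. At time $2\tau$, therefore,
$$
\int\rho u^2\le C\Lambda^4e^{-\tau/(am_*)}+Cm_*,
$$
which tends to $0$ as $\Lambda\to\infty$. Finally, convexity gives $(H(\rho)-H(0))_+\le C\rho$ for $\rho\le2K$. Taking $\Lambda$ large proves the claim. ∎

## 4. Shooting, and the proof of Theorem 1

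**Proposition 4.1.** *Fix $0<a<b<L$ and $0<y_1<y_2<M$. Fix $X_1\in H^2(y_1,y_2)$ mapping $[y_1,y_2]$ into $(0,L)$, with $\min X_1'>0$. There are $\eta_0,C>0$ such that the following holds for $0<\eta\le\eta_0$.*

*Any two $\eta^2$-empty states on $[0,a]$ and $[b,L]$ extend to a state of mass $M$ on $[0,L]$ whose evolution, with $f=0$ and $u(t,0)=u(t,L)=0$, satisfies*
$$
X(\eta,y)=X_1(y)\quad\text{on }[y_1,y_2],\qquad\int(\rho u^2)(\eta)\,dx\le C\eta^{-2}.
$$

*Proof.* *Step 1: a family of initial states.* Fix
$$
0<y_0<y_1<y_2<y_3<M,\qquad a<a'<b'<b.
$$
Choose an increasing affine map $A$ such that $X_*=A^{-1}\circ X_1$ takes values in $(a',b')$. Extend $X_*$ to an $H^2$ map of $[y_0,y_3]$ onto $[a',b']$ with positive derivative. Choose a smooth increasing diffeomorphism $\Psi$ of $[0,L]$ that equals $A$ near $X_*([y_1,y_2])$ and is affine on $[0,a']$ and on $[b',L]$.

The set
$$
\mathcal K=\{X_0\in H^2(y_1,y_2):\ \|X_0-X_*\|_{C^1}\le\delta_0,\ \|X_0-X_*\|_{H^2}\le R\}
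$$
is convex and compact in $C^1$. Extend each $X_0-X_*$ to $[y_0,y_3]$ by a fixed linear operator that is bounded in $C^1$ and in $H^2$, and whose values vanish near $y_0$ and $y_3$. Fix $\delta_0$ so small that
$$
C^{-1}\le X_0'\le C\ \text{ on }[y_0,y_3],\qquad\Psi=A\ \text{ on }X_0([y_1,y_2]).
$$
We choose $R$ later. Constants $C$ do not depend on $R$, $\eta$, $X_0$ or the two given states.

Define the ballistic velocity field $V$ on $[0,\eta]\times[0,L]$ by
$$
V\Big(t,\,x+\frac t\eta(\Psi(x)-x)\Big)=\frac{\Psi(x)-x}\eta.
$$
It vanishes at $x=0$ and $x=L$, and it satisfies
$$
V_t+VV_x=0,\qquad|V|+|V_x|+|V_{xx}|\le C/\eta.
$$

To $X_0\in\mathcal K$ we associate an initial state that extends the two given states, as follows.

* On $[a',b']$, set $\rho(X_0(y))=1/X_0'(y)$.
* On $[a,a']$ and $[b',b]$, choose a positive $H^1$ density, independent of $X_0$, that joins continuously. We require that $[0,a']$ has mass $y_0$, that $[b',L]$ has mass $M-y_3$, and that $\int H(\rho)\le C$. For small $\eta$, a density that is constant on each piece outside thin transition layers will do.
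* On $[a,b]$, set $u=\chi V(0,\cdot)$. Here $\chi\in C_c^\infty((a,b);[0,1])$ is independent of $X_0$ and equals $1$ on $[a',b']$. We choose it so that the part of $[a,b]$ where $\chi\ne1$ has mass at most $\eta^2$.

Let $(\rho,u)$ be the resulting solution, which is global by Lemma 2.1. We write $X_0$ for $X(0,\cdot)$ on all of $[0,M]$, and put
$$
X^b=X_0+\frac t\eta\big(\Psi(X_0)-X_0\big).
$$

*Step 2: the motion is nearly ballistic.* Let
$$
g=u-V,\qquad\mathcal E=\int\Big(\frac{\rho g^2}2+H(\rho)\Big),\qquad\mathcal E^*(t)=\sup_{[0,t]}\mathcal E.
$$
By construction $\mathcal E(0)\le C$. The equations give
$$
\mathcal E'+\int g_x^2=-\int(\rho g^2+p)V_x+\int gV_{xx}.
$$
By (1.2), the first term on the right is at most $C\eta^{-1}(1+\mathcal E)$.

Since $(X-X^b)_t=g(t,X)+V(t,X)-V(t,X^b)$, Gronwall's lemma on $[0,\eta]$ gives
$$
\eta^{-1}\|X-X^b\|_{L^2(0,M)}+\|(X-X^b)_t\|_{L^2(0,M)}\le C\sqrt{\mathcal E^*}. \tag{4.1}
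$$
The function $V_{xx}(t,\cdot)$ vanishes outside $X^b(t,[y_0,y_3])$, and $X^b_y\le C$ on $[y_0,y_3]$. Using $|g(t,x)-g(t,x')|\le\|g_x\|_{L^2}|x-x'|^{1/2}$ and (4.1), we get
$$
\begin{aligned}
\Big|\int gV_{xx}\Big|&\le\frac C\eta\int_{y_0}^{y_3}|g(t,X^b)|\,dy\\
&\le\frac C\eta\Big(\sqrt{\mathcal E}+\|g_x\|_{L^2}\|X-X^b\|_{L^2}^{1/2}\Big)\le\|g_x\|_{L^2}^2+\frac C\eta\sqrt{\mathcal E^*}.
\end{aligned}
$$
Hence $\mathcal E'\le C\eta^{-1}(1+\mathcal E^*)$, and so $\mathcal E\le C$ on $[0,\eta]$. This gives the stated bound on $\int\rho u^2$. Since $X^b_t$ is independent of $t$, (4.1) also gives
$$
\|X-X^b\|_{L^2}\le C\eta,\qquad\|X_t(t)-X_t(0)\|_{L^2}\le C. \tag{4.2}
$$

*Step 3: the stretching is bounded in $H^1$.* On $[y_0,y_3]$, let $q=\log(X_y/X_0')$. By (2.2),
$$
q=\tilde w+\int_0^tp\,ds,\qquad\tilde w(t,y)=w(t,X(t,y))-w(0,X_0(y)),
$$
where $p$ is evaluated along the trajectory. We have $\tilde w_y=X_t(t)-X_t(0)$. By (4.2), the oscillation of $\tilde w(t,\cdot)$ is at most $C$.

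For small $\eta$, the length $\int_{y_0}^{y_3}X_0'e^q\,dy$ lies in $[C^{-1},L]$. The lower bound holds because $X(t,\cdot)$ is increasing and $L^2$-close to $X^b(t,\cdot)$, whose derivative is at least $C^{-1}$ on $[y_0,y_3]$.

As long as $\int_0^tp\,ds\le1$ on $[y_0,y_3]$, these two facts give $|q|\le C$. Then $\rho\le C$ on these particles, so $\int_0^tp\,ds\le C\eta$. By continuity, $|q|\le C$ on $[0,\eta]\times[y_0,y_3]$ when $\eta$ is small.

Next,
$$
q_y=\tilde w_y-\int_0^t\rho p'(\rho)\big(q_y+X_0''/X_0'\big)\,ds.
$$
Gronwall's lemma yields
$$
\|q(\eta)\|_{L^\infty}\le C,\qquad\|q_y(\eta)\|_{L^2}\le C(1+\eta R). \tag{4.3}
$$

*Step 4: the fixed point.* Define $\hat X_0$ on $[y_1,y_2]$ by
$$
\hat X_0(y_1)=X_0(y_1)-\frac{X(\eta,y_1)-X_1(y_1)}{A'},\qquad\hat X_0'=X_1'e^{-q(\eta)}.
$$
The equality $\hat X_0=X_0$ holds exactly when $X(\eta,\cdot)=X_1$ on $[y_1,y_2]$.

By (4.3), $\|\hat X_0-X_*\|_{H^2}\le C_1(1+\eta R)$. Fix $R=2C_1$ and require $\eta\le1/R$. Then this norm is at most $R$.

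On $[y_1,y_2]$, the error $Z=X(\eta,\cdot)-A\circ X_0$ is $O(\eta)$ in $L^2$ by (4.2), and bounded in $H^2$ by (4.3). By interpolation, $\|Z\|_{C^1}\le C\eta^{1/4}$. Moreover,
$$
\hat X_0(y_1)=X_*(y_1)-\frac{Z(y_1)}{A'},\qquad\hat X_0'=X_*'\,\frac{A'X_0'}{A'X_0'+Z'}.
$$
So $\|\hat X_0-X_*\|_{C^1}\le\delta_0$ for small $\eta$.

Thus $X_0\mapsto\hat X_0$ maps $\mathcal K$ into itself. It is continuous in $C^1$, by Lemma 2.1 and the continuous dependence recalled in §2. Schauder's theorem gives a fixed point. ∎

**Proof of Theorem 1.** Choose $[a,b]\subset\omega$. Let $M$ be the total mass, and let $[y_1,y_2]$ be the set of labels of $I$. Put $X_1=\psi\circ X(0,\cdot)$ and fix $\eta\le\min(\eta_0,T/3)$.

The uncontrolled solution $(\rho^\circ,u^\circ)$ is bounded on $[0,T]$. So a single $K$ bounds $(\max\rho^\circ)\exp\int\rho^\circ|u^\circ|$ at all these times. Fix $\tau\le\min(\tau_0,T/6)$ and put $t_1=T-\eta-2\tau>0$.

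Multiply $u^\circ(t_1)$ by a cutoff with values in $[0,1]$ that vanishes on $[a,b]$ and equals $1$ outside a compact subset of $\omega$. Starting from the resulting state, apply Proposition 3.1 with $\delta=\eta^2$ on $[0,a]$, and its mirror image on $[b,L]$.

Extend the two velocities across $[a,b]$ to a field in $L^2_tH^2_x\cap H^1_tL^2_x$. Solve the continuity equation on $[0,L]$ with initial density $\rho^\circ(t_1)$. No particle enters $[0,a]$ or $[b,L]$, so the density there is the one given by Proposition 3.1. Define $f$ by the momentum equation. It lies in $L^2$ and is supported in $[a,b]$.

We now have a controlled solution on $[t_1,T-\eta]$. By Lemma 2.2, its initial state can be reached from $(\rho_0,u_0)$ at time $t_1$. By Lemma 2.2 again, its final state can be replaced by the state given by Proposition 4.1. Take $f=0$ on $[T-\eta,T]$. Then $X(T,\cdot)=X_1$ on $[y_1,y_2]$, which means that $\varphi(T,\cdot)=\psi$ on $I$. ∎

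**Remark 4.2.** Suppose the gas starts from $(1,0)$. Particles close enough to a wall never meet the support of $f$. For them, (2.3) gives $B(T)\in H^1$. Hence $\varphi(T,\cdot)\in H^3$ near the walls, and a general $H^2$ diffeomorphism cannot be reached on all of $[0,L]$.

## 5. Solutions that stop in finite time

From now on $p$ is real-analytic and $f=0$. We regard $u$ as a function of $(t,y)$ and put
$$
e^z=X_y=1/\rho,\qquad Q(z)=p(1)-p(e^{-z}),\qquad\kappa=Q'(0)>0.
$$
The equations become
$$
(e^z)_t=u_y,\qquad u_t=\big(z_t+Q(z)\big)_y. \tag{5.1}
$$
Define
$$
JF(y)=\int_0^y(y-y')F(y')\,dy',\qquad\mathcal P(z)=z_t+Q(z)-J\partial_t^2e^z.
$$
For functions smooth in $t$, system (5.1) is equivalent to
$$
\mathcal P(z)=h(t)+y\,v'(t),\qquad u=v(t)+\int_0^y(e^z)_t\,dy', \tag{5.2}
$$
for some functions $h$ and $v$. Here $v$ is the velocity of the particle $y=0$.

The linear part of $\mathcal P$ is $\mathcal L=\partial_t+\kappa-J\partial_t^2$. We shall invert it both forward and backward in time.

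### 5.1 Function spaces

Fix $M>0$. On $C[0,M]$ we have $\|J^n\|\le M^{2n}/(2n)!$, so $J$ has spectrum $\{0\}$. Let $s(\zeta)$ be the holomorphic solution near $\zeta=0$ of
$$
s+\kappa=\zeta s^2,\qquad s(0)=-\kappa.
$$
The holomorphic functional calculus defines the bounded operators $S=s(J)$ and $(1-JS)^{-1}$, and $S+\kappa=JS^2$. Fix
$$
r_0\ge\max\big(10,\ M^2\|(1-JS)^{-1}\|\big),\qquad r(y)=r_0e^{M-y}.
$$

For $\sigma\ge0$, let $E_\sigma$ be the Banach space of functions on $[0,\infty)\times[0,M]$ whose $t$-derivatives of all orders are continuous, with finite norm
$$
\|F\|_\sigma=\sum_{k\ge0}\frac1{(k!)^2}\sup_{t,y}\,e^{\sigma t}r(y)^k|\partial_t^kF(t,y)|.
$$
Leibniz's rule and the inequality $J(r^{-k-1})\le(k+1)^{-2}r^{-k-1}$ give
$$
\|F\tilde F\|_{\sigma+\sigma'}\le\|F\|_\sigma\|\tilde F\|_{\sigma'},\qquad\|J\partial_tF\|_\sigma\le r_0^{-1}\|F\|_\sigma. \tag{5.3}
$$
All time cutoffs below have values in $[0,1]$ and are of Gevrey order $3/2$. They and their derivatives therefore lie in $E_0$. We call $F$ *flat* if $\partial_t^kF(0,\cdot)=0$ for all $k\ge0$.

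Put
$$
\alpha=\tfrac34\kappa,\qquad\beta=2\alpha,\qquad\text{so that}\quad\alpha<\kappa<\beta.
$$
The operator $\partial_t+\kappa$ has the two right inverses
$$
R_+F=\int_0^te^{-\kappa(t-t')}F(t')\,dt',\qquad R_-F=-\int_t^\infty e^{-\kappa(t-t')}F(t')\,dt'.
$$
We let $R_+$ act on the flat elements of $E_0$ and of $E_\alpha$, and we let $R_-$ act on $E_\beta$. On these spaces they commute with $\partial_t$ and have norm at most $4/\kappa$.

By (5.3), the operators $K_\pm=(1-\kappa R_\pm)J\partial_t$ have norm at most $1/2$. They satisfy $\mathcal L=(\partial_t+\kappa)(1-K_\pm)$. Hence $\mathcal L$ is injective on each of these spaces, and has the bounded right inverse
$$
G_\pm=(1-K_\pm)^{-1}R_\pm.
$$

For $\|z\|_0$ small, define
$$
N_\pm(z)=(1-K_\pm)^{-1}\Big[R_\pm\big(\kappa z-Q(z)\big)+K_\pm\big(e^z-1-z\big)\Big].
$$
In $N_+$ we take $z$ flat. In $N_-$ we take $z\in E_\alpha$, which is allowed because both nonlinearities vanish to second order and so lie in $E_{2\alpha}=E_\beta$. In both cases,
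$$
\mathcal P(z)=\mathcal L\big(z-N_\pm(z)\big). \tag{5.4}
$$

Expand the nonlinearities in power series and use (5.3). This gives $\delta_1\in(0,1/2)$ such that, for $\|z\|_0,\|\tilde z\|_0\le\delta_1$,
$$
\|N_+(z)-N_+(\tilde z)\|_\sigma\le\tfrac12\|z-\tilde z\|_\sigma\qquad(\sigma=0,\alpha), \tag{5.5}
$$
$$
\|N_-(z)-N_-(\tilde z)\|_\beta\le\min\Big\{\tfrac12\|z-\tilde z\|_\beta,\ C\big(\|z\|_\alpha+\|\tilde z\|_\alpha\big)\|z-\tilde z\|_\alpha\Big\}. \tag{5.6}
$$
The operators with subscript $+$ use only the past, and those with subscript $-$ use only the future. Their bounds therefore also hold for norms restricted to $[0,t_1]$ and to $[t_1,\infty)$, respectively.

**Lemma 5.1.** *If $F\in E_\alpha$ is flat and $\|F\|_0$ is small enough, there is a flat $z\in E_\alpha$ with*
$$
\mathcal P(z)=F,\qquad\|z\|_0\le C\|F\|_0\le\delta_1.
$$
*Any flat $\tilde z$ with $\|\tilde z\|_0\le\delta_1$ and $\mathcal P(\tilde z)=F$ on $[0,t_1]$ equals $z$ there.*

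*Proof.* By (5.4), the equation is equivalent to $z=G_+F+N_+(z)$. By (5.5), Picard iteration from $0$ converges in both $E_0$ and $E_\alpha$. Uniqueness follows from (5.5) on $[0,t_1]$. ∎

Only $\|F\|_0$ has to be small here; $\|F\|_\alpha$ may be large.

### 5.2 A Runge theorem

**Lemma 5.2.** *Let $\ell\in E_\alpha$ satisfy $\mathcal L\ell=0$, and let $\delta>0$. There is $h\in E_\beta$, independent of $y$ and vanishing for large $t$, such that*
$$
\|h\|_\alpha+\|G_-h-\ell\|_\alpha\le\delta.
$$

*Proof.* We work with complex-valued functions and take real parts at the end. Let $\mathcal V$ be the closure in $E_\alpha\times E_\alpha$ of the space of pairs $(G_-h,h)$, with $h$ as in the statement. We must show that $(\ell,0)\in\mathcal V$.

*Step 1: exponential solutions.* For $\operatorname{Re}s<-\alpha$ and $s\ne-\kappa$, put
$$
\ell_s=e^{st}(s+\kappa-s^2J)^{-1}1.
$$
Then $\mathcal L\ell_s=e^{st}$, and $s\mapsto(\ell_s,e^{st})$ is holomorphic with values in $E_\alpha\times E_\alpha$.

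If $\operatorname{Re}s<-\beta$, then $\ell_s=G_-e^{st}$, and $e^{st}$ is the limit in $E_\beta$ of its cutoffs at large times. So $(\ell_s,e^{st})\in\mathcal V$ for such $s$.

The set $\{\operatorname{Re}s<-\alpha\}\setminus\{-\kappa\}$ is connected. By the identity theorem, a continuous functional that vanishes on $\mathcal V$ vanishes on all the pairs $(\ell_s,e^{st})$. By the Hahn–Banach theorem, they all belong to $\mathcal V$.

*Step 2: integration around $s=-\kappa$.* Take $s=s(\zeta)$ with $\zeta$ on a small circle around $0$. Then $s+\kappa-s^2J=s^2(\zeta-J)$, so
$$
\Big(e^{ts(\zeta)}(\zeta-J)^{-1}1,\ s(\zeta)^2e^{ts(\zeta)}\Big)\in\mathcal V.
$$
Multiply by $\zeta^n/(2\pi i)$ and integrate over the circle. The second component is holomorphic inside the circle, so we obtain
$$
(e^{tS}J^n1,\,0)\in\mathcal V\qquad(n\ge0).
$$
The functions $J^n1=y^{2n}/(2n)!$ span a dense subspace of $C[0,M]$. The contour formula for $e^{tS}$ shows that $b\mapsto e^{tS}b$ is bounded from $C[0,M]$ to $E_\alpha$. Hence $(e^{tS}b,0)\in\mathcal V$ for all $b\in C[0,M]$.

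*Step 3: there are no other solutions.* We have the factorization
$$
\mathcal L=(1-JS-J\partial_t)(\partial_t-S).
$$
So $\Phi=(\partial_t-S)\ell$ satisfies $\Phi=(1-JS)^{-n}J^n\partial_t^n\Phi$ for every $n$. Since $\ell\in E_\alpha$, we have $\|\partial_t^n\Phi(t)\|_\infty\le C((n+1)!)^2r_0^{-n}$. By the choice of $r_0$,
$$
\|\Phi(t)\|_\infty\le C\,\frac{((n+1)!)^2}{(2n)!}\longrightarrow0\qquad(n\to\infty).
$$
Thus $\ell=e^{tS}\ell(0)$, and Step 2 applies. ∎

**Proposition 5.3 (nonlinear Runge theorem).** *Let $\bar z\in E_\alpha$ satisfy $\|\bar z\|_0\le\delta_1/2$. Suppose that $F=\mathcal P(\bar z)$ lies in $E_0$ and vanishes for large $t$. Then for every $\delta>0$ there are $z$ and $h=h(t)$, both vanishing for large $t$, such that*
$$
\mathcal P(z)=F+h,\qquad\|z-\bar z\|_\alpha+\|h\|_\alpha\le\delta.
$$

*Proof.* By (5.4), the function
$$
\ell=\bar z-N_-(\bar z)-G_-F\in E_\alpha
$$
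satisfies $\mathcal L\ell=0$. Take $h$ from Lemma 5.2 with a small accuracy $\delta'$, and put $z_1=\bar z+G_-h-\ell$. Consider the map
$$
Z\mapsto N_-(z_1+Z)-N_-(\bar z)
$$
on the ball $\|Z\|_\beta\le\delta_1/4$. By (5.6), it is $\frac12$-Lipschitz, and its value at $0$ has norm at most $C(1+\|\bar z\|_\alpha)\delta'$. For small $\delta'$ it has a fixed point $Z$ with $\|Z\|_\beta=O(\delta')$.

The function $z=z_1+Z$ is $O(\delta')$-close to $\bar z$ in $E_\alpha$, and
$$
z=G_-(F+h)+N_-(z).
$$
Hence $z\in E_\beta$ and $\mathcal P(z)=F+h$.

Choose $t_1$ such that $F+h=0$ for $t\ge t_1$. On $[t_1,\infty)$ we then have $z=N_-(z)$. There (5.6) gives $\|z\|_\beta\le\frac12\|z\|_\beta$, so $z=0$ for $t\ge t_1$. ∎

### 5.3 Attaching new gas to old gas

The reflection $y\mapsto-y$ commutes with $\mathcal P$. So Lemma 5.1 also holds on $[-M,0]$, with weight $r(|y|)$.

**Lemma 5.4.** *Given $C_0$, there is $\delta_2>0$ with the following property. Suppose that:*

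* *$(z^+,u^+)$ satisfies (5.2) on $[0,\infty)\times[0,M]$, where $z^+$, $h$ and $v'$ vanish for large $t$, $v$ equals a constant $v_0$ on $[0,4]$, and*
$$
\|z^+\|_0+\|h\|_0+\|v'\|_0\le\delta_2; \tag{5.7}
$$
* *$(z^\circ,u^\circ)$ solves (5.1) on $[0,4]\times[-M,0]$, and*
$$
\|\partial_t^k(z^\circ,u^\circ-v_0)(t)\|_{H^1}\le\delta_2C_0^kk!\qquad(k\ge0,\ 0\le t\le4). \tag{5.8}
$$

*Then (5.1) has a strong solution $(z,u)$ on*
$$
\big([1,\infty)\times[-M,0]\big)\cup\big([4,\infty)\times[-M,M]\big)
$$
*that equals $(z^\circ,u^\circ)$ at $t=1$ and equals $(z^+,u^+)$ for $t\ge4$, $y\ge0$. Moreover $|z|\le1/2$, and $|u(t,0)-v_0|\le1/3$ for $1\le t\le4$.*

*Proof.* Take a cutoff $\theta$ supported in $(0,3)$ and equal to $1$ on $[1,2]$. Take a cutoff $\theta_+$ equal to $0$ for $t\le3$ and to $1$ for $t\ge4$. Put
$$
b=\theta z^\circ(\cdot,0)+\theta_+z^+(\cdot,0),\qquad v_-=v+\theta\,\big(u^\circ(\cdot,0)-v_0\big).
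$$
For $y\in[-M,0]$, define
$$
F=\begin{cases}\mathcal P(\theta z^\circ),&t\le2,\\ b'+Q(b)+y\,v_-',&t\ge1.\end{cases}
$$
The two formulas agree on $[1,2]$ by (5.2). The function $F$ is flat and vanishes for large $t$. We have $\|F\|_0\le C\delta_2$, by (5.7), (5.8) and the identity $\partial_tz^+(t,0)=h-Q(z^+(t,0))$.

Let $z^-$ be the solution given by Lemma 5.1. By uniqueness, $z^-=\theta z^\circ$ for $t\le2$. At $y=0$, both $z^-$ and $b$ solve $z_t+Q(z)=F(t,0)$ with zero initial value. Hence $z^-(t,0)=b(t)$.

For $t\ge1$, define $u^-$ by (5.2) with $v_-$ in place of $v$. Then $(z^-,u^-)$ solves (5.1) and equals $(z^\circ,u^\circ)$ on $[1,2]$. For $t\ge4$ it has the same values at $y=0$ as $(z^+,u^+)$.

It remains to check regularity in $y$. Each of $z^\pm$ vanishes identically at some time and solves the ordinary differential equation
$$
z_t+Q(z)=\mathcal P(z)+J\partial_t^2e^z, \tag{5.9}
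$$
whose right side lies in $C_tH^1_y$. So $z^\pm\in C^1_tH^1_y$. Since the values at $y=0$ match, the glued function $z$ also lies in $C^1_tH^1_y$.

The glued $u$ is continuous and satisfies $u_y=e^zz_t$, so it lies in $C_tH^2_y\cap C^1_tL^2_y$. Thus (5.1) holds across $y=0$. The two stated bounds hold when $\delta_2$ is small. ∎

## 6. Proofs of Theorems 2 and 3

**Lemma 6.1.** *Consider (5.1) on the circle $\mathbb R/(L+1)\mathbb Z$. There is $C_0$ such that, for all $K,\delta>0$, there is $T_*(K,\delta)$ with the following property. Suppose that $z(0)=0$, and that $u(0)\in H^1$ has mean $v_0$ and satisfies $\|u(0)-v_0\|_{L^2}\le K$. Then the solution is global, and for some $t_*\le T_*$,*
$$
\|\partial_t^k(z,u-v_0)(t)\|_{H^1}\le\delta C_0^kk!\qquad(k\ge0,\ t_*\le t\le t_*+4).
$$

*Proof.* Subtracting a constant from $u$, assume that $v_0=0$. We have $(u-z_y)_t=Q(z)_y$. Together with the energy identity, this gives
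$$
\frac d{dt}\int\Big(\frac{u^2}2+\frac{(u-z_y)^2}2+2e^zH(e^{-z})\Big)dy+\int\big(e^{-z}u_y^2+Q'(z)z_y^2\big)\,dy=0.
$$
Since $e^z$ has mean $1$, the function $z(t,\cdot)$ vanishes somewhere. Hence $\|z\|_\infty\le C(K)$. The solution is therefore global, as in Lemma 2.1, and
$$
\int_0^\infty\|(z,u)\|_{H^1}^2\,dt\le C(K).
$$
So for any $\delta'>0$ there is a time, at most $C(K)/\delta'^2$, at which $\|(z,u)\|_{H^1}\le\delta'$. Take this time as the origin.

For complex $\nu$ near $1$, consider on $[0,5]$ the system
$$
z_t=\nu e^{-z}u_y,\qquad u_t=\nu\big(e^{-z}u_y+Q(z)\big)_y.
$$
Its residual and its initial value define a map, holomorphic in $\nu$ and in $(z,u)$ near $0$,
$$
H^1_tH^1_y\times(L^2_tH^2_y\cap H^1_tL^2_y)\longrightarrow L^2_tH^1_y\times L^2_tL^2_y\times(H^1)^2.
$$
At $\nu=1$ and $(z,u)=0$, the derivative in $(z,u)$ is an isomorphism, by maximal regularity for the heat equation.

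The implicit function theorem gives a solution of norm at most $C\delta'$, holomorphic in $\nu$ on a fixed disc around $1$. For real $\nu$, uniqueness shows that this solution is $(z,u)(\nu t)$. Cauchy's estimates give the claim for $t\in[1,5]$, once $C\delta'\le\delta$. ∎

### Proof of Theorem 2

Rescaling density, time and velocity, we may assume that $\bar\rho=1$. Reflecting in $x$, we may assume that $\bar u\le0$. In §5 take $M=2L+6|\bar u|+12$. Let $\delta_2$ be given by Lemma 5.4 for the constant $C_0$ of Lemma 6.1.

Between successive stages we may change the state outside $[0,L]$ freely, since only the restriction to $[0,L]$ matters.

*Step 1: the incoming gas.* This step does not involve the initial state.

If $\bar u<0$, take $z^+=0$, $h=0$ and $v\equiv v_0=\bar u$.

If $\bar u=0$, take a cutoff $\chi$ equal to $1$ on $[0,L+3]$ and to $0$ on $[L+4,\infty)$. For $0<\varepsilon\le1/4$, put
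$$
v(t)=-\varepsilon\chi(\varepsilon t),\qquad v_0=-\varepsilon.
$$
Then $v'$ is flat, vanishes for large $t$, and satisfies $\|v'\|_0\le C\varepsilon^2$. For small $\varepsilon$, Lemma 5.1 gives $\bar z\in E_\alpha$ with
$$
\mathcal P(\bar z)=yv',\qquad\|\bar z\|_0\le C\varepsilon^2.
$$
Proposition 5.3 then gives $z^+$ and $h$, vanishing for large $t$, with $\mathcal P(z^+)=h+yv'$. For every sufficiently small $\varepsilon$, they can be chosen to satisfy (5.7). Fix such an $\varepsilon$.

In both cases, define $u^+$ by (5.2). Then $(z^+,u^+)=(0,\bar u)$ for large $t$.

*Step 2: forgetting the initial state.* We use Proposition 4.1, translated to the interval $[-1,L+3]$, with total mass $L+2$ and
$$
[a,b]=[L+1,L+2],\qquad X_1(y)=y-1\ \text{ on }[1,L+1].
$$
Fix an admissible $\eta\le1$. It does not depend on the initial state.

Extend $(\rho_0,u_0)$ to a state on $[-1,L+1]$ with zero velocity at both ends. By Proposition 3.1, it can be made $\eta^2$-empty within time $1$. On $[L+2,L+3]$, take gas at rest with a sufficiently small constant density. Then apply Proposition 4.1.

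Within total time $2$ we reach a state satisfying
$$
\rho=1\ \text{ on }[0,L],\qquad\|u\|_{L^2(0,L)}\le C,
$$
where $C$ is independent of $(\rho_0,u_0)$.

*Step 3: relaxation.* Extend this state to the circle of length $L+1$, with density $1$ and with an $H^1$ velocity of mean $v_0$. By using thin transition layers, we keep the $L^2$ norm of the velocity bounded independently of $(\rho_0,u_0)$. Let this periodic state evolve freely.

By Lemma 6.1, after a waiting time that is bounded independently of $(\rho_0,u_0)$, estimate (5.8) holds for four units of time, on every label interval of length $M$. Shift time so that this period is $[0,4]$. Shift the labels so that, at time $1$, the particle $y=0$ is at
$$
x=L+3|v_0|+1.
$$

*Step 4: replacing the gas.* From time $1$ on, follow the solution given by Lemma 5.4. Let $\xi(t)$ be the position of the particle $y=0$, so that
$$
X(t,y)=\xi(t)+\int_0^ye^z\,dy'.
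$$
Since $|\xi'-v_0|\le1/3$ on $[1,4]$, we have
$$
L\le\xi\le L+3|v_0|+2\ \text{ on }[1,4],\qquad L\le\xi(4)\le L+2.
$$
For $t\ge4$ we have $\xi'=v\le0$. We choose a final time $T_1$ as follows.

* If $\bar u<0$, let $T_1\le4+(L+2)/|\bar u|$ be the time at which $\xi=0$.
* If $\bar u=0$, then $\int_4^\infty|v|\,dt\in[L+2,L+4]$. Choose $T_1$ beyond the supports of $v$ and $z^+$. Then $\xi(T_1)\in[-4,0]$.

Since $e^z>1/2$, the labels $[-M,0]$ and $[0,M]$ each occupy a length at least $M/2=L+3|\bar u|+6$. Consequently, the interval $[0,L]$ is covered:

* by the labels $[-M,0]$ for $1\le t\le4$;
* by the labels $[-M,M]$ for $4\le t\le T_1$;
* by the labels $[0,M]$ at time $T_1$.

We have thus obtained a solution on $[0,L]$ that equals $(1,\bar u)$ at time $T_1$. The total time used is bounded independently of $(\rho_0,u_0)$. Afterwards we keep the constant state. ∎

### Proof of Theorem 3

We use two known results.

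**(a) Small-data global existence** (Matsumura–Nishida [21]; see Kawashima [16] for general dimension). If $\|(\rho_0-\bar\rho,u_0)\|_{H^3(\mathbb R^d)}$ is small enough, there is a global solution with $(\rho-\bar\rho,u)\in C_tH^3(\mathbb R^d)$ and
$$
\sup_t\|(\rho-\bar\rho,u)\|_{H^3}^2+\int_0^\infty\big(\|\nabla\rho\|_{H^2}^2+\|\nabla u\|_{H^3}^2\big)dt\le C\|(\rho_0-\bar\rho,u_0)\|_{H^3}^2.
$$

**(b) Local controllability at nonzero velocity** (Ervedoza–Glass–Guerrero [7, Theorem 1.1]). If $\bar u\in\mathbb R^d\setminus\{0\}$, there is a neighbourhood of $(\bar\rho,\bar u)$ in $H^2(\Omega)$ all of whose elements can be driven exactly to $(\bar\rho,\bar u)$ in a fixed time. The solution satisfies $\rho\in C_tH^2$ and $u\in C_tH^2\cap L^2_tH^3$.

Rescale and translate so that $\bar\rho=1$, $\lambda+2\mu=1$ and $\Omega\subset\{0<x_1<L\}$. Every solution of (1.1) on $[0,L]$ with $f=0$ then gives a planar solution $(\rho(t,x_1),u(t,x_1)e_1)$ in $\Omega$.

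Apply Steps 1 and 4 of the previous proof with $\bar u=0$ and $(z^\circ,u^\circ)=(0,-\varepsilon)$. For every small $\varepsilon>0$, this gives a planar solution from $(1,-\varepsilon e_1)$ to $(1,0)$. In this case the right side of (5.9) is $C^1$ in $y$ on each side of $y=0$. So $z\in C^1_tW^{1,6}_y$, and the planar solution has the regularity stated in Theorem 3.

Fix $\varepsilon$ and $\delta$ so small that $(\rho_0-1,u_0+\varepsilon e_1)$ has an extension to $\mathbb R^d$ that is small enough for (a). By Galilean invariance, we get a global solution with the given data in $\Omega$, for which $(\rho-1,u+\varepsilon e_1)$ satisfies the estimate in (a).

By that estimate, for any prescribed tolerance there is a uniformly bounded time at which $\|\nabla(\rho,u)\|_{H^2}$ is below the tolerance. The Gagliardo–Nirenberg inequality and the $L^2$ bound then make $(\rho-1,u+\varepsilon e_1)$ small in $L^\infty$, and hence in $H^2(\Omega)$.

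Now use (b) to reach $(1,-\varepsilon e_1)$ exactly. Follow the planar solution to $(1,0)$, and remain there until a common final time $T$. ∎
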